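\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\BA}{\mathbb A}\newcommand{\BB}{\mathbb B}\newcommand{\BC}{\mathbb C}
\newcommand{\BL}{\mathbb L}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}\newcommand{\ff}{\mathfrak f}\newcommand{\fh}{\mathfrak h}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nm}{\mathrm{Nm}}\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\Img}{\mathrm{Im}\,}
\newcommand{\pair}[1]{\langle #1\rangle}

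\begin{document}

\title{Modularity of arithmetic theta kernels for indefinite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kudla's generating series of special cycles on a unitary Shimura variety is a Chow-valued theta kernel for the quasi-split group $U(r,r)$. For ball quotients over a totally real field $F\neq\BQ$, we construct such a kernel for every unitary group that is indefinite at all real places, quasi-split or not and of any signature. This defines arithmetic theta lifts from all these groups, and contains a new proof of Kudla's modularity conjecture for these varieties. The construction rests on Liu's description of the Albanese variety. The proof rests on two extension theorems for modular forms given along a dense family of subvarieties.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a CM extension with $F\neq\BQ$. Let $V$ be a hermitian space of signature $(n-1,1),(n,0),\dots,(n,0)$ with $n\geq2$, and $S$ the associated tower of compact ball quotients. Kudla \cite{Kud04} conjectured that the generating series of special cycles
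\begin{equation}\label{series}
\sum_T Z_T(\phi)\,q^T,\qquad Z_T(\phi)\in\Ch^r(S)_\BC,
\end{equation}
is a modular form on $U(r,r)$. Liu \cite{Liu11} proved this for $r=1$, following Yuan, S.~Zhang and W.~Zhang \cite{YZZ}. Raum \cite{Rau} recently proved it for all $r$. For $r=1$, Qiu \cite{Qiu} lifted the result to arithmetic Chow groups.

The purpose of modularity is arithmetic theta lifting. The integral of \eqref{series} against a cusp form is a cycle which generalizes a Heegner point. For $n=2r$, Li and Liu \cite{LL} showed under certain hypotheses that its height is a central $L$-derivative.

However, \eqref{series} is a Fourier expansion along a Siegel parabolic subgroup. So it exists only for $U(W)$ with $W$ split, while the classical theta kernel exists for every $W$. This is a real loss. For $n=2r$, theta dichotomy attaches to a representation $\pi$ of $U(V)$ one $n$-dimensional space $W_v$ at each finite place. If one of them is nonsplit, then special cycles on $S$ do not see $\pi$ at all.

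In this paper we construct a Chow-valued theta kernel for every $W$ that is indefinite at all real places. We do not prescribe its Fourier coefficients. We prescribe its values at CM points, as products of morphisms from $S$ to CM abelian varieties. Qiu \cite{Qiu} points out that the Picard variety of $S$ is CM for $n>2$, so that divisors on the generic fiber give few interesting lifts. For us this fact is the source of the cycles.

The closest earlier results are as follows. In cohomology, kernels for all $W$ were studied by Bergeron, Millson and Moeglin \cite{BMM}, following Kudla and Millson \cite{KM86,KM90}. They factor the Schwartz forms into one-forms, and use the Lefschetz $(1,1)$-theorem when $\dim W=2$. Liu \cite{Liu21a} determined the Albanese variety. His doubling formula for CM data relates a product of two Albanese morphisms to the series of special divisors. He also proposed a mixed lifting for quasi-split groups of odd rank \cite{Liu21b}.

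\subsection{Main result}

The \emph{type} of a hermitian line is the list $\Phi$ of its signs at the real places of $F$. A \emph{frame} of a hermitian space $W$ is an orthogonal decomposition $\ff:W=\ell_1\oplus\dots\oplus\ell_m$ into lines. It determines a CM point $x_\ff$ of the symmetric domain $D_W$ of $U(W)$. We call $W$ \emph{indefinite} if it is so at every real place. Equivalently, $W$ has a frame whose types satisfy $\Phi_2=-\Phi_1$.

Theta series for a line $\ell$ of type $\Phi$ are one-forms on $S$. Each has a canonical lift
$$\alpha_\ell\in\Hom(\fm_\Phi,\fh(S))$$
to Chow motives, where $\fm_\Phi$ is a rank one summand of $\fh^1$ of a CM abelian variety $B_\Phi$; see \S\ref{alb}. We have $\fm_\Phi\otimes\fm_{-\Phi}\simeq\BL$, the Lefschetz motive. A \emph{kernel} on $W$ is an equivariant map from the finite Weil representation to holomorphic automorphic forms on $U(W)$ of parallel weight $n$; see Definition \ref{kernel}.

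\begin{thm}\label{main}
Let $W$ be a hermitian space with a frame of type $(\Phi_1,\dots,\Phi_m)$, where $\Phi_2=-\Phi_1$. There is a unique kernel $\Theta_W$ on $W$, with values in
$$\Hom(\fm_{\Phi_1}\otimes\dots\otimes\fm_{\Phi_m},\fh(S))\subset\Ch^{m-1}(S\times B_{\Phi_3}^\vee\times\dots\times B_{\Phi_m}^\vee)_\BC,$$
such that $\Theta_W(x_\ff)=\alpha_{\ell_1}\cdots\alpha_{\ell_m}$ for every frame $\ff$ of this type.
\end{thm}

There is no condition on the level, the Schwartz function or the ramification. Thus every holomorphic cusp form $f$ on $U(W)$ of the relevant weight has arithmetic theta lifts
$$\Theta_W(\phi,f)=\int_{U(W)(F)\backslash U(W)(\BA_F)}\Theta_W(g,\phi)\,\overline{f(g)}\,dg .$$
If $W$ has signature $(r,r)$ everywhere, we use frames of type $(\Phi,-\Phi,\dots,\Phi,-\Phi)$. Then $\Theta_W$ takes values in $\Ch^r(S)_\BC$. The split case recovers Raum's theorem for $F\neq\BQ$, which we do not use.

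\begin{cor}\label{cor1}
If $W$ is split of dimension $2r$, then \eqref{series} is the Fourier expansion of $\Theta_W$. Moreover, on a finite cover, each $Z_T(\phi)$ is the pullback of a polynomial in divisor classes on the Albanese variety.
\end{cor}

The nonsplit spaces account for the representations missed by special cycles. Pass from $S$ to the adelic tower of Shimura varieties, as in \S\ref{dich}. Let $\cD^r$ be the span of the $r$-fold products of values of the divisor kernels $\Theta_P$, where $P$ runs over all indefinite planes. It contains every $Z_T(\phi)$. The next statement is of Gross--Kohnen--Zagier type.

\begin{cor}\label{cor2}
Let $n=2r$ and let $\pi$ be an irreducible admissible representation of $U(V)(\BA_F^\infty)$. For finite $v$, let $W_v$ be the unique $n$-dimensional space to which $\pi_v$ has a nonzero theta lift.

(1) We have $\Hom(\cD^r,\pi)=0$ unless the $W_v$ are the completions of a global space $W$ of signature $(r,r)$ everywhere.

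(2) If they are, then $\dim\Hom(\cD^r,\pi)\leq\dim\Hom(\sigma,\cA_{\mathrm{hol}}(W))$. Here $\sigma$ is the big theta lift of $\pi$, and $\cA_{\mathrm{hol}}(W)$ is the space of holomorphic automorphic forms of the weight of $\Theta_W$.

(3) If this $W$ is not split, then every map $\cD^r\to\pi$ kills all $Z_T(\phi)$.
\end{cor}

\subsection{Sketch of the proof}

For $m=2$ the products are divisors, and the theorem follows from its cohomological version. So for general $m$ we know that the products are modular when a frame is rotated inside an indefinite plane. We have to glue these modular forms.

For $m=3$, fix a cusp. The subvarieties through it define a formal Fourier--Jacobi series. The group has $F$-rank one, so the symmetry used in the automatic convergence theorems \cite{BR,Rau,Pol} is absent. Instead we show that a theta function of index $X$ is controlled by its values at torsion points whose denominators have norm a small multiple of $X$. A Sturm bound controls these values by coefficients of index at most $X/2$. This recursion gives convergence. The expansions at two cusps agree on a totally real submanifold of maximal dimension, so they are equal.

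For $m\geq4$, induction gives modular forms on a dense family of subdomains. The case $m=3$ shows that they agree on intersections. A maximum principle bounds them uniformly, and then they glue.

Several ideas are borrowed. Computing Fourier--Jacobi coefficients on special divisors, and enlarging $V$, come from \cite{YZZ}. Specialization to torsion points is used in \cite{AIP,Rau}. Quantitative Sturm bounds as a route to convergence are due to Pollack \cite{Pol}. Comparing theta one-forms for two frames is a seesaw argument; as far as we recall, it also underlies \cite{OAI}.

\subsection{Limitations}

We work on the generic fiber, over $\BC$. We do not treat spaces $W$ that are definite at some real place. We prove no height formula for the new lifts. In particular, for $m=n$ we do not show that they are nonzero when the central derivative is.

\section{Some notations and conventions}

\subsection{}
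Let $d=[F:\BQ]>1$ and identify $E\otimes\BR=\BC^d$. Norms and traces of numbers are taken down to $\BQ$. Write $\BA=\BA_F$, and $\BA^\infty$ for its finite part. For a group $G$ over $F$, write $G(\BR)=G(F\otimes\BR)$. Hermitian spaces are nondegenerate, and their forms are linear in the first variable.

A point of $D_W$ is a tuple of orthogonal decompositions $W_v=W_v^+\oplus W_v^-$ into definite subspaces, for $v\mid\infty$. By weak approximation, $W$ has a frame of every type allowed by its signatures. Since $U(W)(F)$ is dense in $U(W)(\BR)$, the frames of one type give a dense subset of $D_W$.

\subsection{}
Let $v_0$ be the place where $V$ is indefinite, and $\BB$ the ball of negative lines in $V_{v_0}$. Fix $o\in\BB$ and a generator $e_o$ of $o$. Let $S$ be the tower of quotients $\Gamma\backslash\BB$ by neat congruence subgroups $\Gamma\subset SU(V)(F)$. Groups attached to $S$ are direct limits over $\Gamma$, and $U(V)(F)$ acts on them. Let $L$ be the first Chern class of the Hodge bundle, which is ample.

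For $t\in F$ totally positive, let $V^t$ be the set of vectors of norm $t$. For $y\in V^t$, let $i_y:\Gamma_y\backslash\BB_y\to\Gamma\backslash\BB$ be the map from the ball quotient of $y^\perp$. Put $Z(y)=i_{y*}1$ and $Z_t(\phi)=\sum_{y\in\Gamma\backslash V^t}\phi(y)Z(y)$. Put $Z_0(\phi)=-\phi(0)L$.

\subsection{}
Fix a nonzero totally imaginary element of $E$, and use it to make $V\otimes_EW$ a symplectic space over $\BQ$. Let $\mathrm H$ be its Heisenberg group. Let $\cS(V,W)=\cS_\infty\otimes\cS^\infty$ be the space of smooth functions on $\mathrm H(\BQ)\backslash\mathrm H(\BA_\BQ)$ with the standard central character. Let $\theta$ be evaluation at the identity. The pair $(\cS,\theta)$ is functorial for isometries, and multiplicative for orthogonal sums in $V$ or in $W$. Unitary splitting characters extend the action of the rational points to the Weil representation of $U(V)(\BA)\times U(W)(\BA)$ \cite{Kud94}. We give $D_W$ the complex structure for which theta series of totally positive spaces are holomorphic.

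The point $o$ and a point $x\in D_W$ determine a line of Gaussians in $\cS_\infty$, and commuting creation operators $a(X)$ for $X\in(V\otimes W)_\BR$. Let $W_x$ be $W_{v_0}$ with the complex structure for which $w\mapsto a(y\otimes w)$ is linear when $y\in o^\perp$. It is the given structure on one of $W_{v_0}^\pm$ and the conjugate one on the other. Put
$$\cL_x=(\text{Gaussian line})\otimes\det W_x,\qquad \cE_x=\cL_x\otimes\cS^\infty.$$
Then $\cL$ is a homogeneous holomorphic line bundle on $D_W$, and sections of $\cL^{-1}$ have parallel weight $n$. For $W=W'\oplus W''$ there is a canonical isomorphism $\cE_{(x',x'')}=\cE_{x'}\otimes\cE_{x''}$. Products such as $\alpha_{\ell_1}\cdots\alpha_{\ell_m}$ are maps on $\cE_{x_\ff}$ through this isomorphism.

\subsection{}
\begin{defn}\label{kernel}
A \emph{kernel} on $W$ with values in a $\BC$-vector space $C$ is a $U(W)(F)$-invariant family of linear maps $\Theta(x):\cE_x\to C$, for $x\in D_W$, such that $\Theta(\cdot,\phi)\in H^0(D_W,\cL^{-1})\otimes C$ for every $\phi\in\cS^\infty$.
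\end{defn}

Fix a nonzero vector $\epsilon$ in one fiber of $\cL$. Then $\Theta(g,\phi)=\Theta(g(\epsilon\otimes\phi))$ is a holomorphic automorphic form on $U(W)(\BA)$. Since $F\neq\BQ$, the Koecher principle applies: such forms have moderate growth, and those of a given level form a finite-dimensional space.

\begin{lem}\label{scalar}
To prove Theorem \ref{main}, it suffices to find, for each linear form $\lambda$ on the target and each $\phi\in\cS^\infty$, a holomorphic section of $\cL^{-1}$ with value $\lambda\circ(\alpha_{\ell_1}\cdots\alpha_{\ell_m})(\cdot\otimes\phi)$ at every frame of the given type.
\end{lem}
\begin{proof}
By density the section is unique. So it is bilinear in $(\lambda,\phi)$. It is $U(W)(F)$-equivariant because the $\alpha_\ell$ are functorial for isometries. For fixed $\phi$ it lies in a finite-dimensional space of modular forms, in which a form is determined by its values at finitely many frames. Interpolation at these frames defines $\Theta_W(\cdot,\phi)$.
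\end{proof}

We assume $n\geq4$ until \S\ref{smalln}.

\section{Albanese classes and divisors}

\subsection{Theta forms}

For $w\in W_x$, let $A(w)$ be the operator-valued one-form $\xi\mapsto a(\xi e_o\otimes w)$ on $T_o\BB=\Hom(o,o^\perp)$. For $\epsilon=\phi_\infty\otimes(w_1\wedge\dots\wedge w_m)\in\cL_x$, put
$$\varphi(\epsilon)=A(w_1)\wedge\dots\wedge A(w_m)\,\phi_\infty .$$
These are the Kudla--Millson Schwartz forms \cite{KM86,BMM}. The function $h\mapsto\theta(h\varphi(\epsilon)\otimes\phi)$ on $SU(V)(\BR)$ descends to a closed $m$-form $\eta_W(\epsilon\otimes\phi)$ on $S$. For a line $\ell$ we fix $\epsilon$ and write $\eta_\ell(\phi)$. The definition gives three properties.

\begin{itemize}
\item[(T1)] We have $\eta_{W'\oplus W''}=\eta_{W'}\wedge\eta_{W''}$ on $D_{W'}\times D_{W''}$.
\item[(T2)] For $h\in U(V)(F)$, we have $h^*\eta_\ell(h\phi)=\chi(h)\eta_\ell(\phi)$, where $\chi$ is a unitary character trivial on $SU(V)(F)$.
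\item[(T3)] Let $V=V'\oplus V''$ with $V''$ totally positive. Move $o$ into the ball of $V'$ by $SU(V)(\BR)$. Then $\eta_\ell(\phi'\otimes\phi'')$ restricts on that ball to $\theta(\phi'')\,\eta_\ell(\phi')$. Here $\theta(\phi'')$ is formed with the Gaussian at infinity.
\end{itemize}

\begin{thm}[Kudla--Millson \cite{KM90}]\label{KM}
For an indefinite plane $P$, the class $[\eta_P]$ is a kernel with values in $H^2(S,\BC)$. If $P$ is split, identify $\cS^\infty$ with the Schwartz space of $V(\BA^\infty)$. Then, in a suitably scaled standard trivialization of $\cL$, we have $[\eta_P](\tau,\phi)=\sum_t[Z_t(\phi)]q^t$, where $q^t=e^{2\pi i\Tr(t\tau)}$.
\end{thm}

Holomorphy comes from an archimedean identity, namely that the lowering operators send $\varphi$ to exact forms. So it holds for anisotropic $P$ too.

\subsection{Albanese classes}\label{alb}

We use the following consequence of \cite[Theorem 1.1]{Liu21a} and its proof. There $B_\Phi$ is the variety $A_\mu$, for a splitting character $\mu$ whose infinity type is determined by $\Phi$.

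\begin{thm}[Liu]\label{liu}
(1) The classes of the forms $\eta_\ell(\phi)$, for all lines $\ell$, span $H^1(S,\BC)$.

(2) For each type $\Phi$ there are a CM abelian variety $B_\Phi$ and an eigenvector $b_\Phi\in H^1(B_\Phi,\BC)$ of its CM field with the following property. For every line $\ell$ of type $\Phi$, each $[\eta_\ell(\phi)]$ is a linear combination of pullbacks of $b_\Phi$ by morphisms $\Gamma\backslash\BB\to B_\Phi$.
\end{thm}

Negating the form on $\ell$ conjugates the theta forms. So we may take $B_{-\Phi}=B_\Phi$ and $b_{-\Phi}=\overline{b_\Phi}$.

We use contravariant Chow motives with $\BC$-coefficients. Let $\fm_\Phi\subset\fh^1(B_\Phi)$ be the eigenspace containing $b_\Phi$. A summand of the motive of an abelian variety is zero if its cohomology is \cite{Kim}. Hence a polarization gives $\fm_\Phi\otimes\fm_{-\Phi}\simeq\BL$. We scale this isomorphism so that $b_\Phi\otimes b_{-\Phi}$ is the standard generator. In particular $\fm_\Phi$ is invertible. So the symmetry of $\fm_\Phi\otimes\fm_\Phi$ is a scalar, and cohomology shows that it is $-1$.

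Recall that $\Hom(\fh^1(B),\fh(S))=\mathrm{Mor}(S,B)\otimes\BC$. So $[\eta_\ell(\phi)]$ lifts to $\Hom(\fm_\Phi,\fh(S))$, uniquely up to the constants $\Hom(\fm_\Phi,\mathbf1)$. Write $\int_S$ for the pushforward to a point, divided by the degree of $L^{n-1}$. It does not depend on the level.

\begin{defn}
Let $\alpha_\ell(\phi)$ be the unique lift of $[\eta_\ell(\phi)]$ that is \emph{normalized}, meaning $\int_S\alpha_\ell(\phi)L^{n-1}=0$. A class $D\in\Ch^1(S)_\BC$ is \emph{normalized} if $\int_SD\,\alpha_\ell(\phi)L^{n-2}=0$ for all $\ell$ and $\phi$.
\end{defn}

By uniqueness, (T2) holds for $\alpha_\ell$. Exchanging two lines of the same type gives one sign from $\fm_\Phi\otimes\fm_\Phi$ and one from $\det W_x$. Therefore, as maps on $\cE_x$,
\begin{equation}\label{swap}
\alpha_\ell\,\alpha_{\ell'}=\alpha_{\ell'}\,\alpha_\ell\qquad\text{if $\ell$ and $\ell'$ have the same type.}
\end{equation}

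\begin{lem}\label{noinv}
Let $V'\subset V$ be indefinite at $v_0$, of dimension $n'$. Let $W'$ have odd dimension $k<n'$. Let $\Lambda$ be a linear form on $\cS^\infty(V',W')$ on which $U(V')(F)$ acts by a unitary character trivial on $SU(V')(F)$. Then $\Lambda=0$.
\end{lem}
\begin{proof}
By strong approximation, $\Lambda$ is $SU(V')(\BA^\infty)$-invariant. Fix a finite place $v$ split in $E$ and a vector $\phi^v$ away from $v$. Then $\Lambda_v=\Lambda(\cdot\otimes\phi^v)$ is an $\mathrm{SL}_{n'}(F_v)$-invariant distribution on $n'\times k$ matrices.

Choose $z\in E$ with $z\bar z=1$ that is a unit away from $v$ but not at $v$. Replacing $z$ by a power, we may assume that it fixes $\phi^v$. Then $z$ multiplies $\Lambda_v$ by a number of absolute value $1$.

The group $\mathrm{SL}_{n'}$ is transitive on the matrices of rank $j$ with a given row space. The invariant measure there is the Haar measure on $n'\times j$ matrices. So the invariant distributions have a finite filtration, on whose graded pieces $z$ acts by scalars of absolute value $|z|_v^{\pm n'(j-k/2)}$. As $k$ is odd, none of these is $1$. Hence $\Lambda_v=0$.
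\end{proof}

\begin{lem}\label{norm}
(1) In the situation of \textup{(T3)} with $\dim V'\geq2$, the restriction of $\alpha_\ell(\phi'\otimes\phi'')$ to the tower $S'$ of $V'$ is the normalized lift of $\theta(\phi'')[\eta_\ell(\phi')]$.

(2) The classes $L$ and $Z(y)$ are normalized. So is $\alpha_\ell(\phi)\alpha_{\ell'}(\phi')$ when $\ell$ and $\ell'$ have opposite types.

(3) A normalized divisor class that is homologically trivial is zero.
\end{lem}
\begin{proof}
(1) Consider $\phi'\mapsto\int_{S'}\alpha_\ell(\phi'\otimes\phi'')L^{\dim S'}$. By (T2), Lemma \ref{noinv} with $k=1$ applies to its composite with any linear form. So the restriction is normalized. Now use (T3).

(2) The class $L$ is normalized by definition, and $Z(y)$ by (1). For the product, apply Lemma \ref{noinv} with $k=3$ to $\int_S\alpha_\ell\alpha_{\ell'}\alpha_{\ell''}L^{n-2}$.

(3) Such a class $D$ lies in $\mathrm{Pic}^0\otimes\BC$. By Theorem \ref{liu} (1), the motive $\fh^1(S)$ is the sum of the images of the $\alpha_\ell(\phi)$. So the zero-cycle $D\cdot L^{n-2}$ has trivial Albanese image. By hard Lefschetz, $D=0$.
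\end{proof}

\subsection{Planes}

\begin{prop}\label{plane}
For an indefinite plane $P$, there is a kernel $\Theta_P$ with values in $\Ch^1(S)_\BC$ such that $\Theta_P(x_\ff)=\alpha_\ell\alpha_{\ell'}$ for every frame $P=\ell\oplus\ell'$, of any type. If $P$ is split, then $\Theta_P(\tau,\phi)=\sum_tZ_t(\phi)q^t$.
\end{prop}
\begin{proof}
By (T1) and Lemma \ref{norm} (2), the values of $[\eta_P]$ at a frame are the classes of the normalized divisors $\alpha_\ell\alpha_{\ell'}$. By density, every value of $[\eta_P]$ is the class of a normalized divisor. This divisor is unique by Lemma \ref{norm} (3), and it defines $\Theta_P$. The rest follows from Theorem \ref{KM}, since each $Z_t(\phi)$ is normalized.
\end{proof}

By density, the condition in Theorem \ref{main} is now equivalent to the following. For every orthogonal decomposition $W=P\oplus\ell_3\oplus\dots\oplus\ell_m$ with $\ell_i$ of type $\Phi_i$,
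\begin{equation}\label{restr}
\Theta_W|_{D_P}=\Theta_P\cdot\alpha_{\ell_3}\cdots\alpha_{\ell_m}.
\end{equation}

\section{Hermitian spaces of dimension three}

In this section we prove Theorem \ref{main} for $m=3$. First, we give two analytic lemmas. Then we construct a Fourier--Jacobi series and prove that it converges. Finally, we change the cusp.

\subsection{Two lemmas}

Let $H=Ee\oplus Ee'$ be a split plane, with $e,e'$ isotropic and $\pair{e,e'}=1$. Let $m(a)\in U(H)$ send $(e,e')$ to $(ae,\bar a^{-1}e')$. A holomorphic automorphic form $f$ on $U(H)$ of weight $n$ gives series $f_h(\tau)=\sum_tc_t(h)q^t$ for $h\in U(H)(\BA^\infty)$. Here $t$ is zero or totally positive. For $a\in E^\times$, automorphy gives
\begin{equation}\label{levi}
|c_t(m(a)h)|=\Nm(a)^{-n/2}|c_{ta\bar a}(h)|.
\end{equation}

\begin{lem}\label{sturm}
There are constants $C,T,y_0>0$ and a compact set $\Omega_H\subset U(H)(\BA^\infty)$ such that every such $f$, of any level, satisfies
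$$|c_t(1)|\leq C\,e^{2\pi y_0\Tr\, t}\sup_{h\in\Omega_H}\sum_{\Tr\, t'\leq T}|c_{t'}(h)|.$$
\end{lem}
\begin{proof}
By reduction theory, choose $y_0$ and an open compact $\Omega_H\ni1$ such that the pairs $(\tau,h)$ with $h\in\Omega_H$ and all $\Img\tau_v>y_0$ meet every $U(H)(F)$-orbit. Let $\Sigma<\infty$ be the supremum of $|f_h(\tau)|$ over $h\in\Omega_H$ and $\Img\tau=(y_0,\dots,y_0)$.

The frequencies $t$ are nonnegative. So raising $\Img\tau$ is convolution with a product of Poisson kernels. Hence $|f_h|\leq\Sigma$ whenever all $\Img\tau_v\geq y_0$. The pairs with $h\in\Omega_H$ and $\Img\tau=(y_0/2,\dots,y_0/2)$ are relatively compact modulo $U(H)(F)$. So $|f_h|\leq C_1\Sigma$ on them, with $C_1$ independent of $f$.

Let $p\in L^1(\BR^d)$ be the kernel that raises the height from $y_0/2$ to $y_0$. Choose $p'\in L^1(\BR^d)$ with compactly supported Fourier transform and $\|p-p'\|_1\leq1/(2C_1)$. Writing $p=(p-p')+p'$, we get, for some $T$ depending only on $p'$,
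$$\Sigma\leq\tfrac12\Sigma+\|p'\|_1\sup_{h\in\Omega_H}\sum_{\Tr\, t'\leq T}|c_{t'}(h)|.$$
Finally, $|c_t(1)|\leq e^{2\pi y_0\Tr\, t}\Sigma$.
\end{proof}

Fix numbers $\kappa_v>0$. Give each factor of $\BC^d$ its usual complex structure or the conjugate one. For $t\in\BR_{>0}^d$ and an entire function $\vartheta$ on $\BC^d$, put
$$\|\vartheta\|_t(u)=|\vartheta(u)|\exp\Big(-2\pi\sum_v\kappa_vt_v|u_v|^2\Big).$$

\begin{lem}\label{sample}
For every $\varepsilon>0$ there are $C,R$ with the following property. If all $t_v\geq R$ and $\|\vartheta\|_t$ is bounded, then $\sup_u\|\vartheta\|_t(u)\leq C\sup\|\vartheta\|_t(a/c)$. The last supremum is over $a,c\in\cO_E$ with
\begin{equation}\label{den}
\tfrac12\varepsilon\sqrt{t_v}\leq|c_v|\leq\varepsilon\sqrt{t_v}\quad\text{for all }v.
\end{equation}
\end{lem}
\begin{proof}
Suppose not. Then there are $t_j$ with all coordinates tending to infinity, and $\vartheta_j$ with $\sup\|\vartheta_j\|_{t_j}=1$, whose suprema over the points $a/c$ tend to $0$. Choose $u_j$ with $\|\vartheta_j\|_{t_j}(u_j)\geq1/2$. There are entire functions $\vartheta_j'$ with
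$$\|\vartheta_j\|_{t_j}(u_j+w/\sqrt{t_j})=\|\vartheta'_j\|_1(w).$$
By Montel's theorem we may assume that $\vartheta'_j$ converges locally uniformly to some $\vartheta'\neq0$.

Consider the $\cO_E$-modules
$$\Lambda_j=\{(a-cu_j,\ c/\sqrt{t_j}):a,c\in\cO_E\}\subset\BC^d\times\BC^d.$$
The point $u=a/c$ has coordinate $w$ equal to the first entry divided by the second. After passing to a subsequence, $\Lambda_j$ converges in the Chabauty topology to a closed $\cO_E$-submodule $\Lambda$. Then $\vartheta'(s'/s)=0$ whenever $(s',s)\in\Lambda$ and $\varepsilon/2<|s_v|<\varepsilon$ for all $v$.

The module $\Lambda$ contains $(1,0)$. It surjects onto the second factor, since $a$ can be chosen to keep $a-cu_j$ bounded. It has countably many components, so its identity component also surjects. That component is a module over $E\otimes\BR=\BC^d$. Hence it contains $\{(\beta s,s):s\in\BC^d\}$ for some $\beta\in\BC^d$. Thus $\vartheta'(\beta+1/s)=0$ for $s$ in an open set, a contradiction.
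\end{proof}

\subsection{The Fourier--Jacobi series}

Let $W$ be indefinite of dimension $3$ and $G=U(W)$. By the Hasse--Minkowski theorem, $W$ has an isotropic vector $e$. Write $W=H\oplus\ell$ with $H$ as above and $\ell=Ew$. The type $\Phi$ of $\ell$ is the majority sign of $W$. Fix a linear form $\lambda$ on $\Hom(\BL\otimes\fm_\Phi,\fh(S))$.

Let $N$ be the unipotent radical of the stabilizer $Q$ of $Ee$. It is a Heisenberg group. For $u\in E$, let $n(u)\in N$ be the element with $n(u)e'=e'+uw-\frac12u\bar u\pair{w,w}e$. We use the Siegel domain
$$D_W=\{(\tau,u)\in\BC^d\times\BC^d:\Img\tau_v>\kappa_v|u_v|^2\text{ for all }v\}.$$
Here $D_H=\{u=0\}$, and $n(u_0)$ translates $u$ by $u_0$ and preserves $\Img\tau_v-\kappa_v|u_v|^2$. We trivialize $\cL$ by a holomorphic $N(\BR)$-invariant section. Write
$$\lambda(\Theta_H\cdot\alpha_\ell)(\tau,\phi)=\sum_tc_t(\phi)q^t,\qquad\phi\in\cS^\infty(V,W).$$

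\begin{lem}\label{FJ}
There are entire functions $\vartheta_t(u,\phi)$, linear in $\phi$, such that $\vartheta_t(0,\phi)=c_t(\phi)$ and $q^t\vartheta_t(u,\phi)$ is invariant under the simultaneous action of $N(F)$ on $(\tau,u)$ and $\phi$. In particular,
\begin{equation}\label{value}
\|\vartheta_t(\cdot,\phi)\|_t(u)=|c_t(n(u)^{-1}\phi)|\qquad\text{for }u\in E,\ t\neq0.
\end{equation}
\end{lem}
\begin{proof}
In the mixed model, $\phi$ is a function on $V(\BA^\infty)$ with values in $\cS^\infty(V,\ell)$. The group $N(\BA^\infty)$ preserves its support and its value at $0$. So we can take $\vartheta_0=c_0(\phi)$.

Let $t\neq0$ and let $\Gamma$ fix $\phi$. Then $\Gamma$ fixes all $G(\BA^\infty)$-translates of $\phi$. Proposition \ref{plane} and the projection formula give the finite sum
$$c_t(\phi)=\sum_{y\in\Gamma\backslash V^t}\lambda\big(i_{y*}(\alpha_\ell(\phi(y))|_{\BB_y})\big).$$
Fix $y$. Write $\phi$ as a sum of tensors $\phi_1\otimes\phi_2$, with $\phi_1\in\cS^\infty(Ey,W)$ and $\phi_2\in\cS^\infty(y^\perp,W)^{\Gamma_y}$. By Lemma \ref{norm} (1), such a tensor contributes $\theta(\phi_1(y))\,\Lambda_y(\phi_2(0))$ to the $y$-th term, for a linear form $\Lambda_y$.

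The second factor is $N(\BA^\infty)$-invariant. For the first, consider the holomorphic theta series of the totally positive line $Ey$, with Schwartz function $\phi_1$. In the mixed model it is a sum over the vectors of $Ey$. Its term indexed by $y$ is $N(F)$-invariant, and has the form $q^t\vartheta(u)$ with $\vartheta$ entire and $\vartheta(0)=\theta(\phi_1(y))$. Multiply by the second factor, and sum over the tensors and over $y$.
\end{proof}

\subsection{Convergence}

\begin{prop}\label{conv}
The series $\Theta^e(\tau,u,\phi)=\sum_tq^t\vartheta_t(u,\phi)$ converges locally uniformly on $D_W$.
\end{prop}
\begin{proof}
Fix $\phi$ and write $c_t(g)=c_t(g\phi)$ for $g\in G(\BA^\infty)$. Let $\delta(g)$ be the product, over the finite places of $E$, of the sup norms of $g^{-1}e$ in the basis $e,w,e'$. It is left $N(\BA^\infty)$-invariant, and $\delta(m(a)g)=\Nm(a)\delta(g)$. For $t\neq0$, call $\Nm(t)\delta(g)$ the \emph{index} of $(t,g)$, and put
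$$\beta(t,g)=\Nm(t)^{-n/2}|c_t(g)|.$$
By \eqref{levi}, the pairs $(t,m(a)g)$ and $(ta\bar a,g)$ have the same index and the same $\beta$. Both quantities are also left $U(\ell)(F)$-invariant. Let $M(X)$ be the supremum of $\beta$ over pairs of index at most $X$.

First, $M(X)$ is finite. Choose a compact set $\Omega$, stable under $m(\widehat\cO_E^\times)$, with $G(\BA^\infty)=Q(F)\Omega$. Using units, we need only consider pairs $(t,n(u)^{-1}\omega)$ with $u\in E$, $\omega\in\Omega$, $\Nm(t)\ll X$, and all $t_v$ comparable to $\Nm(t)^{1/d}$. There are finitely many vectors $\omega\phi$, and the relevant $t$ lie in a fixed lattice. Each function \eqref{value} is continuous and periodic, hence bounded.

Second, we bound $M(X)$ recursively. Let $\varepsilon>0$, to be chosen below. Pairs as above with $\Nm(t)$ bounded contribute a constant. For the others, Lemma \ref{sample} and \eqref{value} let us assume, at the cost of a constant factor, that $u=a/c$ with $c$ satisfying \eqref{den}. Put
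$$g=m(\bar c)\,n(u)^{-1}\omega,\qquad t_1=t/(c\bar c).$$
Then $\beta(t,n(u)^{-1}\omega)=\beta(t_1,g)$, and $\varepsilon^{-2}\leq t_{1,v}\leq4\varepsilon^{-2}$. The numbers $c_{t'}(hg)$ are the coefficients of a holomorphic automorphic form in $h\in U(H)(\BA)$. So Lemma \ref{sturm} gives
\begin{equation}\label{low}
\beta(t_1,g)\ll_\varepsilon\sup_{h\in\Omega_H}\sum_{\Tr\, t'\leq T}|c_{t'}(hg)|.
\end{equation}

The map $\bar c\,n(u)m(\bar c)^{-1}$ sends $e$ to $e$, and $e'$ to $c\bar ce'+a\bar cw-\frac12a\bar a\pair{w,w}e$. So $\bar c\,(hg)^{-1}e$ lies in a fixed compact subset of $W(\BA^\infty)$, independent of $\varepsilon$. Hence
$$\delta(hg)\ll\Nm(c)\leq\varepsilon^{2d}\Nm(t)\ll\varepsilon^{2d}X .$$
Choose $\varepsilon$ so small that every pair $(t',hg)$ in \eqref{low} with $t'\neq0$ has index at most $X/2$.

The center of $N$ consists of the transvections along $e$. Conjugating by $hg$ gives the transvections along $(hg)^{-1}e$. These fix $\phi$ when their parameter lies in $c\bar c$ times a fixed open subgroup of $\BA^\infty$. So $c_{t'}(hg)=0$ unless $c\bar c\,t'$ lies in a fixed lattice. Thus the sum in \eqref{low} has $O(X)$ nonzero terms.

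For $t'=0$, \eqref{levi} gives $|c_0(hg)|\ll\delta(hg)^{-n/2}$. The matrix $c^2\bar c\,hg$ has bounded denominators, so $\delta(hg)\gg X^{-3}$. Altogether, there is $A$ such that
$$M(X)\leq X^A\big(1+M(X/2)\big)\qquad\text{for large }X.$$
Therefore $M(X)\leq\exp(O(\log^2X))$.

Finally, on a compact subset of $D_W$, \eqref{value} and continuity give
$$|q^t\vartheta_t(u,\phi)|\leq\Nm(t)^{n/2}M(\Nm(t))\,e^{-\rho\Tr\, t}$$
for some $\rho>0$. The sum over totally positive $t$ in a lattice converges.
\end{proof}

\subsection{Change of cusp}

The section $\Theta^e$ is $N(F)$-invariant, and $N(F)$ is transitive on the nondegenerate planes $H'\ni e$. Hence
\begin{equation}\label{through}
\Theta^e|_{D_{H'}}=\lambda(\Theta_{H'}\cdot\alpha_{H'^\perp})\qquad\text{for all such }H'.
\end{equation}

\begin{lem}\label{cusp}
The section $\Theta^e$ does not depend on $e$.
\end{lem}
\begin{proof}
By \eqref{through} and density, it depends only on $Ee$. Two distinct isotropic lines span a split plane. So it suffices to compare $\Theta^e$ and $\Theta^{e'}$. Put $\nu=\pair{w,w}$. For $s\in E^\times$, let
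$$k_s=se-(\nu/\bar s)e'+w.$$
Then $\pair{k_s,k_s}=-\nu=\pair{e,k_s}\pair{k_s,e'}$. So the line $k=Ek_s$ has type $-\Phi$, and the projections of $e$ and $e'$ to $k^\perp$ are nonzero and orthogonal. They span lines $\ell_1,\ell_2$ of type $\Phi$.

Let $x_s$ be the point of the frame $k\oplus\ell_1\oplus\ell_2$. We have $e\in k\oplus\ell_1$ and $e'\in k\oplus\ell_2$. By \eqref{through}, Proposition \ref{plane} and \eqref{swap},
$$\Theta^e(x_s)=\lambda(\alpha_k\alpha_{\ell_1}\alpha_{\ell_2})=\lambda(\alpha_k\alpha_{\ell_2}\alpha_{\ell_1})=\Theta^{e'}(x_s).$$

At each real place, a point of $D_W$ is a line of the minority sign. Use the coordinates $(s,s')$ of its generator $se+s'e'+w$. They are holomorphic or antiholomorphic, according to the place. The points $x_s$ are dense in the manifold $\{s'_v=-\nu_v/\bar s_v\text{ for all }v\}$, which is totally real of maximal dimension. So the two holomorphic sections coincide.
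\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $m=3$]
Let $\Theta$ be the common section. By Lemma \ref{scalar}, we must show that $\Theta|_{D_P}=\lambda(\Theta_P\cdot\alpha_\ell)$ for every decomposition $W=P\oplus\ell$ with $P$ indefinite, split or not.

By the Hasse--Minkowski theorem, $P$ represents every element of $F^\times$. So $P$ has a frame $k\oplus\ell'$ with $k\oplus\ell$ split. Such frames give a dense set of points $x\in D_P$. At these points, \eqref{through} and \eqref{swap} give
$$\Theta(x)=\lambda(\alpha_k\alpha_\ell\alpha_{\ell'})=\lambda(\alpha_k\alpha_{\ell'}\alpha_\ell)=\lambda(\Theta_P(x)\cdot\alpha_\ell).\qedhere$$
\end{proof}

\section{Hermitian spaces of higher dimension}

\subsection{An extension theorem}

Let $\dim W\geq4$. Let $\Phi$ be a type such that, at each real place $v$, the sign $\Phi(v)$ occurs at least twice in $W_v$ and the opposite sign occurs at least once. Put $G=SU(W)(\BR)$.

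A \emph{real line} is a tuple $\ell=(\ell_v)$ of complex lines $\ell_v\subset W_v$ of sign $\Phi(v)$. Put
$$D(\ell)=\{x\in D_W:\ell_v\subset W_v^{\Phi(v)}\text{ for all }v\}.$$
We call $\ell$ \emph{rational} if it comes from a line in $W$. Then $D(\ell)=D_{\ell^\perp}$. Rational lines are dense among real lines.

\begin{thm}\label{ext}
Let $\Delta\subset SU(W)(F)$ be a congruence subgroup. For each rational $\ell$, let $f_\ell$ be a holomorphic section of $\cL^{-1}$ on $D(\ell)$. Assume that the family is $\Delta$-equivariant, and that $f_\ell=f_{\ell'}$ on $D(\ell)\cap D(\ell')$. Then the $f_\ell$ are the restrictions of one holomorphic section on $D_W$.
\end{thm}

Fix a real line $\ell_0$ and a point $x_0\in D(\ell_0)$, with stabilizer $K\subset G$. Let $J=\prod_vSU(\ell_{0,v}^\perp)$. It is semisimple without compact factors. At no place does it preserve a nonzero totally isotropic subspace. So it lies in no proper parabolic subgroup of $G$.

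We control the cusps by the following result of Eskin and Margulis, which is established in the proof of \cite[Theorem 2.1]{EM}.

\begin{thm}[Eskin--Margulis]\label{EM}
Let $J\subset G$ be a connected semisimple subgroup without compact factors that lies in no proper parabolic subgroup. Let $\mu_0$ be a compactly supported probability measure whose support generates $J$. Then there are a convolution power $\mu$ of $\mu_0$, a continuous proper function $u:\Delta\backslash G\to[0,\infty)$, and constants $0<c<1$ and $b$, such that
\begin{equation}\label{drift}
\int u(gh)\,d\mu(h)\leq c\,u(g)+b\qquad\text{for all }g\in G.
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{ext}]
Call two real lines \emph{transverse} if they differ at every place. Definite planes of a given sign form an open orbit at each place. This gives the following fact.
\begin{itemize}
\item[$(*)$] Let $\ell,\ell'$ be transverse and $x\in D(\ell)\cap D(\ell')$. If $(\ell_j,\ell'_j)\to(\ell,\ell')$, then $x$ is a limit of points of $D(\ell_j)\cap D(\ell'_j)$.
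\end{itemize}
Since $\Phi(v)$ occurs twice, every $x\in D(\ell)$ lies on $D(\ell')$ for some real $\ell'$ transverse to $\ell$.

For rational $\ell$, let $G_\ell=\{g\in G:g\ell_0=\ell\}$. Fix a unit vector $\epsilon\in\cL_{x_0}$. Define $f$ on $\bigcup_\ell G_\ell$ by $f(g)=f_\ell(g\epsilon)$.

First, we show that $f$ is locally bounded. Apply Theorem \ref{EM} with $\mu_0$ bi-invariant under $K\cap J$. In the bounded realization of $J/(K\cap J)$, the function $h\mapsto f(gh)$ is a holomorphic function times a fixed automorphy factor. The sub-mean value inequality gives
\begin{equation}\label{submean}
\log|f(g)|\leq\int\log|f(gh)|\,d\mu(h)+C_0,
\end{equation}
with $C_0$ independent of $g$ and $\ell$.

Suppose $f_\ell\neq0$, and put $s_\ell=\sup_{G_\ell}(\log|f|-u)$. We check that it is finite. Let $Y=\Delta_\ell\backslash G_\ell$, where $\Delta_\ell$ is the stabilizer of $\ell$. It maps properly to $\Delta\backslash G$. Let $u_R$ be the infimum of $u$ over the points of $Y$ at distance at least $R$ from a base point. Then $u_R\to\infty$. By \eqref{drift}, $u_R\leq c\,u_{R+R_0}+b$, where $R_0$ bounds the support of $\mu$. So $u_R$ grows exponentially. By moderate growth, $\log|f|$ grows at most linearly in the distance. Hence $s_\ell<\infty$.

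Choose $g\in G_\ell$ with $\log|f(g)|-u(g)\geq s_\ell-1$. By \eqref{submean} and \eqref{drift},
$$s_\ell-1+u(g)\leq s_\ell+c\,u(g)+b+C_0 .$$
So $u(g)$ is bounded independently of $\ell$. Translating $\ell$ by $\Delta$, we may assume that $g$ lies in a fixed compact set $\Omega$.

Now $|f_\ell(gx_0)|\geq e^{s_\ell-1}$. On the unit ball about $gx_0$ in $D(\ell)$, we have $|f_\ell|\ll e^{s_\ell}$ uniformly in $\ell$. By Cauchy's estimates there is $\varepsilon>0$, independent of $\ell$, such that $|f_\ell|\geq e^{s_\ell-2}$ on the $\varepsilon$-ball.

By $(*)$ and the compactness of $\Omega$, there is a finite set of rational lines $\ell'$ with the following property. For each $g\in\Omega$, the $\varepsilon$-ball about $gx_0$ in $D(g\ell_0)$ meets one of the $D(\ell')$. At a point of intersection $f_\ell=f_{\ell'}$. So $e^{s_\ell-2}$ is bounded by the maximum of finitely many fixed sections on a fixed compact set. Therefore $|f|\ll e^u$ on $\bigcup_\ell G_\ell$.

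Second, $f$ extends continuously to $G$. Let $g_j\to g$ with each $g_j\ell_0$ rational. The functions $h\mapsto f(g_jh)$ on $J$ form a normal family. Any limit defines a holomorphic section on $D(g\ell_0)$. By $(*)$, it agrees with $f_{\ell'}$ on $D(g\ell_0)\cap D(\ell')$ for every rational $\ell'$ transverse to $g\ell_0$. By $(*)$ again, these intersections are dense in $D(g\ell_0)$. So the limit is unique. Thus $f$ extends to a continuous function on $G$ that is holomorphic along every coset $gJ$.

Finally, let $g\in G$, and let $k\in K$ be such that $k\ell_0$ is transverse to $\ell_0$. Approximate $(g\ell_0,gk\ell_0)$ by rational pairs and apply $(*)$. This shows that the sections on $D(g\ell_0)$ and $D(gk\ell_0)$ agree at $gx_0$. Such $k$ are dense in $K$. So $f$ descends to a continuous section of $\cL^{-1}$ on $D_W$.

As a distribution on $G$, $f$ is killed by the Cauchy--Riemann operators of $J$, hence by their $K$-conjugates. These span the Cauchy--Riemann operators of $G$, since $K$ acts irreducibly on the latter at each place. So the section is holomorphic.
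\end{proof}

\subsection{Proof of Theorem \ref{main} for $n\geq4$}

We use induction on $m$. Let $m\geq4$ and $\Phi=\Phi_m$. Since $\Phi_2=-\Phi_1$, the hypotheses on signs in Theorem \ref{ext} hold. For a line $\ell\subset W$ of type $\Phi$, the space $\ell^\perp$ has frames of type $(\Phi_1,\dots,\Phi_{m-1})$. So we have the family $\Theta_{\ell^\perp}\cdot\alpha_\ell$ on $D(\ell)$.

We check that these families agree on intersections. Suppose that $\ell\neq\ell'$ and $D(\ell)\cap D(\ell')\neq\emptyset$. Then $R=\ell+\ell'$ is a definite plane of sign $\Phi$, and the intersection is $D_{R^\perp}$. Write $R=\ell_*\oplus\ell=\ell'_*\oplus\ell'$ orthogonally. The space $R^\perp$ has frames $k\oplus\ell_3\oplus\dots\oplus\ell_{m-1}$ of type $(-\Phi,\Phi_3,\dots,\Phi_{m-1})$, and their points are dense in $D_{R^\perp}$. By \eqref{restr} and Proposition \ref{plane}, the two values at such a point are
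$$\alpha_k\alpha_{\ell_*}\cdot\alpha_{\ell_3}\cdots\alpha_{\ell_{m-1}}\cdot\alpha_\ell
\qquad\text{and}\qquad
\alpha_k\alpha_{\ell'_*}\cdot\alpha_{\ell_3}\cdots\alpha_{\ell_{m-1}}\cdot\alpha_{\ell'}.$$
They are equal. Indeed, by the case $m=3$, both $\alpha_k\alpha_{\ell_*}\alpha_\ell$ and $\alpha_k\alpha_{\ell'_*}\alpha_{\ell'}$ are the value of $\Theta_{k\oplus R}$ at the same point.

Fix $\lambda$ and $\phi$, and let $\Delta$ fix $\phi$. Apply Theorem \ref{ext} to $f_\ell=\lambda(\Theta_{\ell^\perp}\cdot\alpha_\ell)(\cdot,\phi)$. The resulting section has the required value at every frame. Lemma \ref{scalar} completes the proof. \qed

\subsection{Proof of Theorem \ref{main} for $n=2,3$}\label{smalln}

Let $V^\sharp=V\oplus V''$, with $V''$ totally positive of dimension $2$. The theta series $\theta(x,\phi'')$ of $V''$ have no common zero on $D_W$. Indeed, a Gaussian vector vanishing at the identity with all its finite adelic translates is zero, by strong approximation for the Heisenberg group.

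By (T3), the forms $\eta_\ell(\phi)$ on $S$ are therefore restrictions of theta forms for $V^\sharp$. So Theorem \ref{liu} (2) holds for $S$, and $\alpha_\ell(\phi)$ is defined as before. Let $\Theta^\sharp_W$ be the kernel for $V^\sharp$. By Lemma \ref{norm} (1), the quotient
$$\Theta_W^\sharp(x,\phi\otimes\phi'')|_S\,\big/\,\theta(x,\phi'')$$
has the required value at each frame where the denominator is nonzero. By density, these quotients glue to $\Theta_W(\cdot,\phi)$.

For a split plane, the pullback formula for special divisors \cite[\S3]{Liu11} says that the series $\sum_tZ_t(\phi\otimes\phi'')q^t$ for $V^\sharp$ restricts to $\theta(\tau,\phi'')\sum_tZ_t(\phi)q^t$. So Proposition \ref{plane} also holds for $n=2,3$. \qed

\section{Applications}

\subsection{Proof of Corollary \ref{cor1}}

Let $W=H^r$, and write $\Theta_W(\tau,\phi)=\sum_Tc_T(\phi)q^T$. On $D_H^r$, the kernel $\Theta_W$ is the product of $r$ copies of $\Theta_H$, since the two agree at frames. Special cycles satisfy the product formula (\cite[Theorem 1.1]{YZZ}, and \cite[\S3]{Liu11} in the unitary case)
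$$Z_{t_1}(\phi_1)\cdots Z_{t_r}(\phi_r)=\sum_{\mathrm{diag}\,T=(t_1,\dots,t_r)}Z_T(\phi_1\otimes\dots\otimes\phi_r).$$
So for every $\phi$, the finite sum of $c_T(\phi)-Z_T(\phi)$ over the $T$ with a given diagonal is zero. Translate $\phi$ by the finite adelic points of the unipotent radical of the Siegel parabolic subgroup. The $T$-th term is multiplied by a character, and these characters are distinct. Hence $c_T(\phi)=Z_T(\phi)$.

Each $c_T(\phi)$ is a linear combination of values of $\Theta_W$ at frames. These are sums of products of classes $\alpha_\ell\alpha_{\ell'}$. Each such class is a combination of pullbacks of divisor classes by morphisms to $B_\Phi\times B_\Phi$, which factor through the Albanese variety. \qed

\subsection{Proof of Corollary \ref{cor2}}\label{dich}

Let $\mathrm{Sh}$ be the tower $U(V)(F)\backslash(\BB\times U(V)(\BA^\infty)/K)$. Let $W$ have signature $(r,r)$ everywhere. Since $\dim W$ is even, we can let $U(V)$ act through the trivial splitting character. Theta lifts are taken with this choice. For planes, the Kudla--Millson form is then $U(V)(\BR)$-invariant. So $\Theta_P$ is $U(V)(F)$-equivariant, and by density so is $\Theta_W$. On the component of $\mathrm{Sh}$ indexed by $h\in U(V)(\BA^\infty)$, take the class $\Theta_W(\cdot,h\phi)$. This defines a map
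$$\Theta_W:\cS^\infty(V,W)\to\cA_{\mathrm{hol}}(W)\otimes\Ch^r(\mathrm{Sh})_\BC,$$
equivariant for $U(W)(\BA^\infty)\times U(V)(\BA^\infty)$.

Its values at frames lie in $\cD^r$, so all its values do. Conversely, a product of values of $\Theta_{P_1},\dots,\Theta_{P_r}$ is a value of $\Theta_{P_1\oplus\dots\oplus P_r}$. So an equivariant map $\lambda:\cD^r\to\pi$ is determined by the composites $\lambda\circ\Theta_W$.

Each composite factors through the maximal $\pi$-isotypic quotient $\sigma_W\otimes\pi$ of $\cS^\infty(V,W)$. So it is an element of $\Hom(\sigma_W,\cA_{\mathrm{hol}}(W))$. At a nonsplit finite place, the first occurrences of $\pi_v$ in the two even Witt towers add up to $2n+2$ \cite{SZ}. So exactly one space of dimension $n$ receives a nonzero lift. Thus $\sigma_W=0$ unless $W$ has the completions $W_v$, and these determine $W$. This proves (1) and (2). If that $W$ is not split, then $\lambda\circ\Theta_{H^r}=0$, and (3) follows from Corollary \ref{cor1}. \qed

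\end{document}
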